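\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}

\title{Multilinear multipliers for commuting Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Coifman-Meyer theorem for multilinear spectral multipliers $m(L_1,\ldots,L_n)$ in which every function is analysed by its own operator. The $L_j$ are arbitrary generators of symmetric sub-Markovian semigroups that commute, or whose Dirichlet forms are comparable with those of commuting generators. No product formula, metric, kernel estimate, or product structure is assumed. The theorem covers all exponents $1<p_j<\infty$, with constants independent of the underlying space. It applies to multipliers built from arbitrary symmetric L\'evy exponents, and to twisted paraproducts of any degree with measurable coefficients.
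\end{abstract}
\maketitle

\section{Introduction}

A bounded function $m$ on $(\RR^d)^n$ defines the multilinear Fourier multiplier
$$F_m(f_1,\ldots,f_n)(x)=\frac1{(2\pi)^{nd}}\int m(\xi)\,\hat f_1(\xi_1)\cdots\hat f_n(\xi_n)\,e^{ix\cdot(\xi_1+\cdots+\xi_n)}\,d\xi.$$
If $m$ satisfies the Mikhlin-H\"ormander condition, then $F_m$ maps $L^{p_1}\times\cdots\times L^{p_n}$ to $L^p$ whenever
\begin{equation}\label{eq:exp}
1<p_1,\ldots,p_n<\infty,\qquad 1/p=1/p_1+\cdots+1/p_n.
\end{equation}
This is the theorem of Coifman and Meyer \cite{CM}, completed for $p\le1$ in \cite{GT,KS}. Wr\'obel \cite{W} proposed to replace the Fourier transform by the spectral resolution of an operator on a measure space $(X,\nu)$. Allowing a different operator for each function, one is led to
\begin{equation}\label{eq:Bm}
B_m(f_1,\ldots,f_n)(x)=m(L_1,\ldots,L_n)(f_1\otimes\cdots\otimes f_n)(x,\ldots,x),
\end{equation}
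where $L_j$ acts on the $j$-th factor. Two special cases of \eqref{eq:Bm} have been studied, by unrelated methods.

In the first case all the operators are equal. For $n=2$ and $p>1$ Wr\'obel obtained a Coifman-Meyer theorem under a product formula, which says that a high frequency times a low frequency is a high frequency. He asked whether this assumption can be weakened. Paraproducts for semigroups with off-diagonal decay on doubling spaces were treated by Bernicot \cite{B1}, Frey \cite{F}, and Bernicot, Coulhon, and Frey \cite{BCF}. Close to this case is the dimension-free theorem of Carbonaro, Dragi\v cevi\'c, Kova\v c, and \v Skreb \cite{CDKS}. There the operators may differ, but all are elliptic, and the dual function is smoothed by a semigroup as well.

In the second case $X=\RR^n$ and $L_j=-\partial_j^2$. Now $B_m$ is a twisted paraproduct. No product formula is possible, since a function of low frequency for $L_2$ can be arbitrarily rough for $L_1$. The bilinear problem was posed by Demeter and Thiele \cite{DT} and solved for $p<2$ by Kova\v c \cite{K}, with the help of \cite{B2}. Durcik, Fraccaroli, and Roos \cite{DFR} recently treated $n=3$ in a restricted range of exponents. For related forms see \cite{DST,THT}, and for martingale variants see \cite{KSk,KSt}. These proofs depend on a product structure, which allows one to double a variable or to regard a function as a matrix.

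Our goal is to show that both cases belong to one theorem, and that the only structure it needs is commutativity.

\begin{thm*}[Theorems \ref{thm:para} and \ref{thm:main}]
Let $L_1,\ldots,L_n$ be commuting generators of symmetric sub-Markovian semigroups. Then, for all exponents \eqref{eq:exp},
$$\Big\|\sup_{I}\Big|\int_I L_1e^{-tL_1}f_1\prod_{j=2}^ne^{-tL_j}f_j\,dt\Big|\Big\|_p\le C(p_1,\ldots,p_n)\prod_{j=1}^n\|f_j\|_{p_j},$$
the supremum being over compact intervals in $(0,\infty)$. The operator $B_m$ is bounded in the same range if $m$ satisfies a holomorphic Mikhlin-H\"ormander condition. The ordinary condition suffices if each $L_j$ has a Mikhlin-H\"ormander functional calculus.
\end{thm*}

The result persists when the Dirichlet forms are replaced by comparable ones, and so it covers many non-commuting operators with rough coefficients. It fails for arbitrary pairs of generators.

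The main difficulty is to find a substitute for the matrix structure. Let $h$ be the function against which $B_m$ is tested. At each scale we split $h$, by a variational problem, into a scalar product $u\cdot v$ and a remainder of small operator norm. Here $v$ varies slowly for one generator and $u$ for the other. The splitting is modelled on the weak regularity lemma of Frieze and Kannan \cite{FK} and on singular value thresholding \cite{CCS}. As in \cite{K}, an energy telescopes over the scales. The Euler-Lagrange equations and commutativity then force the local Gram matrices of $u$ and $v$ to agree, so that they vary slowly for both generators. This gives an estimate with large polynomial losses. We remove the losses by combining it with a second monotonicity formula, which does not use commutativity. Finally, the passage from two to $n$ functions follows the principle from rough path theory \cite{L} that iterated integrals of pairs control all the others.

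Section \ref{sec:gen} contains the precise statements and reduces multipliers to paraproducts. The structural estimate is proved in Section \ref{sec:str}. In Sections \ref{sec:bil} and \ref{sec:mul} we deduce the bounds for paraproducts. Section \ref{sec:ex} is devoted to examples.

We write $Y\lesssim Z$ for $Y\le CZ$, where $C$ may change from line to line. Functions may be vector or matrix valued, and $|\cdot|$ is then the Euclidean or the Hilbert-Schmidt norm. For $k\in\ZZ$ we put $t_k=2^{-k}$.

\section{General multilinear multipliers}\label{sec:gen}

Let $(X,\nu)$ be a $\sigma$-finite standard Borel measure space. A non-negative self-adjoint operator $L$ on $L^2=L^2(X,\nu)$ is called a \emph{Markov generator} if $0\le f\le1$ implies $0\le e^{-tL}f\le1$. We do not require conservativity or injectivity. The Dirichlet form of $L$ is $\E_L(f)=\|L^{1/2}f\|_2^2$, taken to be infinite outside the domain of $L^{1/2}$.

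We fix Markov generators $L_1,\ldots,L_n$, $n\ge2$, and assume that
\begin{equation}\tag{CF}\label{eq:CF}
\parbox{0.8\linewidth}{there are strongly commuting Markov generators $A_1,\ldots,A_n$ and $K\ge1$ such that $K^{-1}\E_{A_j}\le\E_{L_j}\le K\E_{A_j}$ for all $j$.}
\end{equation}

The following linear estimates are known. By $\|a_t\|_{V^r}$ we denote the sum of $\sup_t|a_t|$ and the $r$-variation of $t\mapsto a_t$.

\begin{pro}\label{pro:lin}
Let $L$ be a Markov generator, $1<q<\infty$, and $r>2$. Let $\omega$ be holomorphic in the right half-plane, with $|\omega(z)|\lesssim\min(|z|^{1/2},|z|^{-1/2})$ on each smaller sector. Then the functions
$$\|e^{-tL}f\|_{V^r},\qquad\Big(\int_0^\infty|\omega(tL)f|^2\,\frac{dt}t\Big)^{1/2},\qquad\sup_{t>0}|\omega(tL)f|$$
have $L^q$ norms at most $C(q,r,\omega)\|f\|_q$. Moreover, $\omega(tL)f\to0$ a.e.\ as $t\to0$ and as $t\to\infty$.
\end{pro}

For the variation see \cite{LMX}, and for the square function see \cite[Section 1]{CD}. The other two assertions follow from the square function estimates for $\omega(z)$ and $z\omega'(z)$. Taking direct sums shows that the constants do not depend on $L$.

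For a compact interval $I\subset(0,\infty)$ and $f=(f_1,\ldots,f_n)$ set
$$\Pi_I(f)=\int_IL_1e^{-tL_1}f_1\prod_{j=2}^ne^{-tL_j}f_j\,dt,\qquad\Pi^*(f)=\sup_I|\Pi_I(f)|.$$

\begin{thm}\label{thm:para}
Assume \eqref{eq:CF} and \eqref{eq:exp}. Then
$$\|\Pi^*(f)\|_p\le C(K,p_1,\ldots,p_n)\prod_{j=1}^n\|f_j\|_{p_j},$$
and $\Pi_I(f)$ converges a.e.\ and in $L^p$ as $I\uparrow(0,\infty)$.
\end{thm}

To state the multiplier theorem we fix $\rho\ge0$ and $\theta_j\in[0,\pi/2)$ such that
\begin{equation}\tag{IP}\label{eq:IP}
\|L_j^{iy}\|_{L^{p_j}\to L^{p_j}}\le K(1+|y|)^\rho e^{\theta_j|y|},\qquad y\in\RR,\quad j=1,\ldots,n,
\end{equation}
where $L_j^{iy}$ is zero on the kernel of $L_j$. This is no restriction on the operators. By \cite{CD}, \eqref{eq:IP} always holds with $\theta_j=\arcsin|1-2/p_j|$, $\rho=1/2$, and a constant depending only on $p_j$. If the $L_j$ have a Mikhlin-H\"ormander calculus of order $\rho$, then it holds with $\theta_j=0$.

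Let $\Sigma$ be the product of the closed sectors $\{|\arg\la_j|\le\theta_j\}$, with the origin of $\mathbb C^n$ removed. Let $m$ be continuous on $\Sigma$, and holomorphic in $\la_j$ inside the sector whenever $\theta_j>0$. For an integer $s$ put
$$\|m\|_{MH(\theta,s)}=\sup_{|\varphi_j|\le\theta_j}\ \sup_{|\alpha|\le s}\ \sup_{\la\in(0,\infty)^n}|\la|^{|\alpha|}\big|\partial_\la^\alpha\, m(e^{i\varphi_1}\la_1,\ldots,e^{i\varphi_n}\la_n)\big|.$$
For $\theta=0$ this is the usual Mikhlin-H\"ormander norm.

It remains to give a meaning to \eqref{eq:Bm}. Fix a refining sequence of countable partitions of $X$ into sets of finite measure, which generates the $\sigma$-algebra. Let $E_l(x)$ be the cell of the $l$-th partition containing $x$. The restriction of a function on $X^n$ to the diagonal is the a.e.\ limit of its averages over $E_l(x)^n$. Write $\Lambda=\la_1+\cdots+\la_n$ and
$$m_I(\la)=m(\la)\int_I\frac{(2t\Lambda)^se^{-2t\Lambda}}{\Gamma(s)}\,\frac{dt}t.$$
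For $f_j\in L^2\cap L^{p_j}$ we define $B_{m_I}(f)$ by \eqref{eq:Bm}, and $B_m(f)$ as its limit when $I\uparrow(0,\infty)$. The proof below shows that these limits exist and do not depend on the partitions.

\begin{thm}\label{thm:main}
Assume \eqref{eq:CF}, \eqref{eq:exp}, and \eqref{eq:IP}, and let $s>n(\rho+2)$. Then
$$\|B_m(f)\|_p\le\big\|\sup_I|B_{m_I}(f)|\big\|_p\le C\,\|m\|_{MH(\theta,s)}\prod_{j=1}^n\|f_j\|_{p_j},$$
where $C$ depends only on $K,\rho,s$, the $\theta_j$, and the $p_j$.
\end{thm}

\begin{proof}[Proof, assuming Theorem \ref{thm:para}]
We use the Mellin transform, as in \cite{M}. Let $\|m\|_{MH(\theta,s)}=1$ and $M_t(\la)=m(\la/t)(2\Lambda)^se^{-\Lambda}/\Gamma(s)$, so that
$$m_I(\la)=\int_IM_t(t\la)\,e^{-t\Lambda}\,\frac{dt}t.$$
Along products of rays in $\Sigma$ the derivatives of $M_t$ of order at most $s$ are $O(e^{-c|\la|})$, uniformly in $t$. Let $R_j$ be the operation of setting $\la_j=0$, and split
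$$M_t=\sum_{S\subseteq\{1,\ldots,n\}}M_{t,S},\qquad M_{t,S}=\prod_{j\in S}(1-R_j)\prod_{j\notin S}R_j\,M_t.$$
The term with $S=\emptyset$ vanishes.

Let $|S|\ge2$. For $|\alpha|\le s-n$ we have $|(\la\partial_\la)^\alpha M_{t,S}|\lesssim\prod_{j\in S}\min(|\la_j|,1)$. Mellin inversion, rotation of the contours to $\arg\la_j=\pm\theta_j$, and integration by parts give
\begin{gather*}
M_{t,S}(\la)=\int_{\RR^S}c_{t,S}(y)\prod_{j\in S}\la_j^{1/2+iy_j}\,dy,\\
|c_{t,S}(y)|\lesssim\prod_{j\in S}(1+|y_j|)^{1-s/n}e^{-\theta_j|y_j|}.
\end{gather*}
Let $\mathcal G_jg$ be the sum of the three functions in Proposition \ref{pro:lin}, for $L_j$, $g$, $r=3$, and $\omega(z)=z^{1/2}e^{-z}$. By Schwarz's inequality in $t$, the contribution of $S$ converges absolutely and is at most a multiple of
$$\prod_{j\notin S}\mathcal G_jf_j\ \prod_{j\in S}\int_\RR(1+|y|)^{1-s/n}e^{-\theta_j|y|}\,\mathcal G_j(L_j^{iy}f_j)\,dy.$$
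By \eqref{eq:IP} the $j$-th factor has $L^{p_j}$ norm $O(\|f_j\|_{p_j})$, and H\"older's inequality applies.

Now let $|S|=1$, say $S=\{1\}$. Put $g=m(L_1,0,\ldots,0)f_1$, with $m(0)=0$. Since $s>\rho+1$, \eqref{eq:IP} and Meda's multiplier theorem (see \cite{M} and \cite[Section 2]{CD}) give $\|g\|_{p_1}\lesssim\|f_1\|_{p_1}$. The contribution of $S$ equals
$$\Pi_I(g,f_2,\ldots,f_n)-\int_I\partial_t[\omega(tL_1)g]\prod_{j\ge2}e^{-tL_j}f_j\,dt,$$
where now $\omega(z)=\Gamma(s)^{-1}\int_z^\infty(2y)^se^{-2y}\,\frac{dy}y-e^{-z}$. The first term is covered by Theorem \ref{thm:para}. In the second we integrate by parts. The boundary terms are controlled by maximal functions and tend to zero, and the new integral is controlled by two square functions as above.

We have restricted integrals of tensor products to the diagonal by multiplying the factors. This agrees with our definition, by the martingale convergence theorem, Doob's inequality, and dominated convergence.
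\end{proof}

\section{Multiplication operators between commuting resolvents}\label{sec:str}

A Markov generator is called \emph{elementary} if it has the form $c(1-S)$, where $c>0$ and $S$ is a symmetric sub-Markovian operator. In this section and the next $A$ and $B$ are commuting elementary generators. No estimate depends on their norms. Set
\begin{gather*}
P_k=(1+t_kA)^{-1},\qquad Q_k=(1+t_kB)^{-1},\\
\|\xi\|_{A,k}^2=\|\xi\|_2^2+t_k\E_A(\xi),\qquad[\xi]_{A,k}^2=\langle(1-P_k)\xi,\xi\rangle,
\end{gather*}
and define $\|\cdot\|_{B,k}$ and $[\cdot]_{B,k}$ likewise. When $k$ is fixed we drop it from the notation. Note that $\|\xi-P\xi\|_2^2\le[\xi]_A^2\le\min(\|\xi\|_2^2,t\E_A(\xi))$. Commutativity gives $[Q\xi]_A\le[\xi]_A$.

There are a symmetric measure $J\ge0$ and a function $\varkappa\ge0$ such that
\begin{equation}\label{eq:BD}
\E_A(f)=\frac12\iint|f(x)-f(y)|^2\,dJ+\int|f|^2\varkappa\,d\nu.
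\end{equation}
The same holds for $[f]_A^2$, because $1-P$ is elementary too. So both forms obey the usual rules for products of bounded functions and for compositions with Lipschitz maps that vanish at zero. We record some further facts.

\begin{lem}\label{lem:facts}
Let $f,\chi\in L^2$, let $a,g,w$ be bounded, and let $\xi=Pa$. Then
\begin{align}
A|f|^2&\le2f\cdot Af,\label{eq:kato}\\
\|P[fg]-fPg\|_2&\le\sqrt2\,\|g\|_\infty[f]_A,\label{eq:comm}\\
t\E_A(\xi\chi)&\le\|\xi\|_\infty\int|\chi|^2|a|+\|\xi\|_\infty^2\,t\E_A(\chi),\label{eq:cacc}\\
\|P[\xi\,tAf]\|_2^2&\le\|a\|_\infty^2\,t\E_A(f),\label{eq:mult}\\
\int w|f|^2&\le\|Pw\|_\infty\|f\|_A^2\qquad\text{if }w\ge0.\label{eq:schur}
\end{align}
\end{lem}

\begin{proof}
The difference of the two sides of \eqref{eq:kato} is at least $c\int|f(x)-f(y)|^2S(x,dy)$. Schwarz's inequality for the kernel of $P$ gives \eqref{eq:comm}. For \eqref{eq:cacc} use $tA\xi=a-\xi$ in the identity
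$$\E_A(\xi\chi)=\int|\chi|^2\xi A\xi+\frac12\iint\xi(x)\xi(y)|\chi(x)-\chi(y)|^2\,dJ.$$
Next, $\langle P[\xi\,tAf],\chi\rangle=t\E_A(f,\xi P\chi)$. By \eqref{eq:cacc} we have $t\E_A(\xi P\chi)\le\|a\|_\infty^2\|P\chi\|_A^2\le\|a\|_\infty^2\|\chi\|_2^2$, which proves \eqref{eq:mult}. Finally, $|P[w^{1/2}\chi]|^2\le Pw\cdot P|\chi|^2$ shows that $w^{1/2}Pw^{1/2}$ has norm at most $\|Pw\|_\infty$ on $L^2$. This is equivalent to \eqref{eq:schur}.
\end{proof}

A \emph{symbol} is a sequence $h=(h_k)_{k\in\ZZ}$ of real integrable functions with $|h_k|\le1$, all but finitely many of which vanish. Put $\Var h=\sum_k\|h_{k+1}-h_k\|_1$. We associate with $h$ the operators
$$T_k(\xi,\eta)=(P_k[h_k\eta],\,Q_k[h_k\xi]).$$
Let $\mathcal H_k$ be $L^2\oplus L^2$ with the norm $(\|\xi\|_{A,k}^2+\|\eta\|_{B,k}^2)^{1/2}$. Then $T_k$ is self-adjoint on $\mathcal H_k$, and it is a contraction from $L^2\oplus L^2$ to $\mathcal H_k$. We write $[(\xi,\eta)]_k=[\xi]_{A,k}+[\eta]_{B,k}$.

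The following result is the only place where commutativity is used.

\begin{pro}\label{pro:key}
There is an absolute constant $C$ with the following property. For every symbol $h$ and $0<\sigma\le1$ there are numbers $\delta_k\ge0$ with $\sum_k\delta_k^2\le C\sigma^{-C}\Var h$ such that
$$[\Phi(T_k)(\psi,0)]_k\le C\sigma^{-C}\|\Phi\|_{C^5}\big(\delta_k+[\psi]_{A,k}+[\phi]_{B,k}\big)$$
whenever $\Phi$ is supported in $\{\sigma\le|x|\le4\}$, $\phi\in L^2$ is real, $|\phi|\le2$, and $\psi=P_k[h_k\phi]$.
\end{pro}

We may assume that $h\ne0$. The proof needs two lemmata, the first of which is the regularity lemma.

\begin{lem}\label{lem:reg}
Let $0<\e\le1$. There are real functions $r_k\in L^2$ and $u_k,v_k\in L^2(X;\RR^{d_k})$, and numbers $\delta_k>0$ with $\sum_k\delta_k^2\lesssim\e^{-3}\Var h$, such that for every $k$:
\begin{enumerate}
\item[(i)] $|\int r\xi\eta|\le\e\|\xi\|_A\|\eta\|_B$ for all $\xi,\eta\in L^2$;
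\item[(ii)] $Pr^2\le1$, $Qr^2\le1$, $|r|\le2/\e$, and $|u|^2,|v|^2\le1/\e$;
\item[(iii)] $t\E_A(v)+t\E_B(u)\le\delta^2$, and the functions
$$h-r-u\cdot v,\qquad\e(1+tA)v-ru,\qquad\e(1+tB)u-rv$$
have $L^2$ norms at most $\delta$;
\item[(iv)] $\sum_{j\ge1}2^{-j/2}\|r_k-r_{k+2j}\|_2\le\e\delta_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $k$. Let $(u^l,v^l)$ be a minimizing sequence for
$$\|h-u\cdot v\|_2^2+\e(\|v\|_A^2+\|u\|_B^2)$$
over all $d$ and all bounded $u,v\in L^2(X;\RR^d)$. Comparison with $2^{-1/2}(u^l\oplus u^{l'},v^l\oplus v^{l'})$ shows that $u^l\cdot v^l$ is a Cauchy sequence in $L^2$. Let $W$ be its limit and $r=h-W$.

Append to $(u^l,v^l)$ a small multiple of a bounded scalar pair $(\eta,\xi)$. This gives $2\int r\xi\eta\le\e(\|\xi\|_A^2+\|\eta\|_B^2)$. As $A$ and $B$ are bounded, it follows that $r\in L^\infty$ and that (i) holds. Multiplying $(u^l,v^l)$ by a constant close to $1$ gives
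\begin{equation}\label{eq:tight}
2\int rW=\e\lim_l(\|v^l\|_A^2+\|u^l\|_B^2).
\end{equation}
Thus the bounded non-negative quadratic form $\e(\|v\|_A^2+\|u\|_B^2)-2\int r\,u\cdot v$ tends to zero along the sequence, and so does its gradient. That is,
\begin{equation}\label{eq:EL}
\e(1+tA)v^l-ru^l\to0,\qquad\e(1+tB)u^l-rv^l\to0\qquad\text{in }L^2.
\end{equation}

Multiply the first relation by $v^l$ and use \eqref{eq:kato}. Since $rW=r(h-r)\le(h^2-r^2)/2$, we get
$$\e(1+tA/2)|v^l|^2\le(h^2-r^2)/2+o(1),$$
where $o(1)$ refers to the $L^1$ norm. Now apply the positive operator $P_{k+1}$. It follows that $P_{k+1}r^2\le1$ and that $(|v^l|^2-1/\e)_+\to0$ in $L^1$. As $P_k=\frac12(1+P_k)P_{k+1}$, also $P_kr^2\le1$. The same holds for $Q_k$ and $u^l$.

Hence truncating $u^l$ and $v^l$ radially at the height $\e^{-1/2}$ changes them by $o(1)$ in $L^2$. We make this change, which preserves \eqref{eq:tight} and \eqref{eq:EL}. The new products $u^l\cdot v^l$ are bounded by $1/\e$ and converge to $W$ in $L^1+L^2$. Therefore $|W|\le1/\e$, and they converge in $L^2$. This proves (ii).

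We now vary $k$. Let $s_k=\limsup_lt_k(\E_A(v_k^l)+\E_B(u_k^l))$. By \eqref{eq:tight} at the scale $k$ and (i) at the scale $k+1$ we have $2\langle r_k-r_{k+1},W_k\rangle\ge\e s_k/2$. Consequently,
$$\|W_{k+1}\|_2^2-\|W_k\|_2^2\ge\|W_{k+1}-W_k\|_2^2+\frac{\e s_k}2-\frac2\e\|h_{k+1}-h_k\|_1.$$
Since $W_k=0$ for large $|k|$, summation gives
$$\sum_ks_k\lesssim\e^{-2}\Var h,\qquad\sum_k\|r_{k+1}-r_k\|_2^2\lesssim\e^{-1}\Var h.$$
To obtain (iii) and (iv) it remains to take $l=l(k)$ large enough.
\end{proof}

Fix $k$ and let $T_r(\xi,\eta)=(P[r\eta],Q[r\xi])$. By (i) its norm on $\mathcal H$ is at most $\e$. By (ii) and \eqref{eq:schur} it is a contraction on $L^\infty$ and from $L^2$ to $\mathcal H$. We need its powers to be small on $L^\infty$ as well, up to an error of size $\delta$ in $L^2$. For a real pair $\Xi$ set
$$\|\Xi\|_*=\inf\{\delta\|\Xi'\|_\infty+\|\Xi''\|_2:\ \Xi=\Xi'+\Xi''\}.$$

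\begin{lem}\label{lem:star}
There is an absolute constant $C_1\ge1$ such that $\|T_r^3\Xi\|_*\le C_1\sqrt\e\,\|\Xi\|_*$.
\end{lem}

\begin{proof}
The norm of $T_r^3$ on $L^2$ is at most $\e^2$. By symmetry it suffices to take $|a|\le1$, to put $\xi=P[ra]$, $\eta=Q[r\xi]$, $\zeta=P[r\eta]$, and to show that $\|\zeta\|_*\lesssim\sqrt\e\,\delta$.

By (ii) we have $|\xi|,|\eta|\le1$ and $\zeta^2\le P\eta^2$. By \eqref{eq:kato} we have $(1+tB)\eta^2\le2r\xi\eta$. So, for a set $E$ of finite measure and $\vartheta=PQ\one_E=QP\one_E$,
$$\int_E\zeta^2\le2\int\vartheta\,r\xi\eta.$$
Each of $\int\vartheta$, $\int\vartheta|r|$, $t\E_A(\vartheta)$, and $t\E_B(\vartheta)$ is at most $\nu(E)$. Decompose
$$\vartheta=\sum_{j\ge1}2^{-j}\chi_j,\qquad\chi_j=\min\big((2^j\vartheta-1)_+,1\big).$$
Then $\chi_j=\chi_j\chi_{j+1}$, $\chi_j\le2^j\vartheta$, and $\sum_j2^{-j}\|\chi_j\|_2^2\le\nu(E)$. From \eqref{eq:cacc} we get $t\E_A(\chi_j\xi)+t\E_B(\chi_{j+1}\eta)\lesssim4^j\nu(E)$. The factor $4^j$ disappears if we use (i) at the finer scale $k+2j$:
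$$\Big|\int r_{k+2j}\,(\chi_j\xi)(\chi_{j+1}\eta)\Big|\lesssim\e\big(\|\chi_{j+1}\|_2^2+\nu(E)\big).$$
Replacing $r_{k+2j}$ by $r_k$ costs at most $2^{j/2}\nu(E)^{1/2}\|r_k-r_{k+2j}\|_2$. Summing in $j$ and using (iv), we obtain
$$\int_E\zeta^2\le C\e\,\nu(E)+2\e\delta\,\nu(E)^{1/2}\le C'\e\,\nu(E)+\e\delta^2.$$
For $E=\{\zeta^2>2C'\e\}$ this gives $\int_E\zeta^2\le2\e\delta^2$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:key}]
Define $\e$ by $C_1\sqrt\e=(\sigma/2)^3$, apply Lemma \ref{lem:reg}, and fix $k$. Put $\delta'=\delta+[\psi]_A+[\phi]_B$. In this proof $f\simeq g$ means that $\|f-g\|_2\le C\e^{-C}\delta'$. We call $f$ \emph{$A$-slow} if $\|f\|_\infty\le C\e^{-C}$ and $[f]_A\le C\e^{-C}\delta'$, and we define $B$-slow functions likewise. The constants are absolute; in particular they do not depend on $d_k$.

The functions $v,\psi$ are $A$-slow, and $u,\phi$ are $B$-slow. The class of $A$-slow functions is closed under products and under $P$ and $Q$. If $f$ is $A$-slow and $\|g\|_\infty\le C\e^{-C}$, then $Pf\simeq f$, and $P[fg]\simeq fPg$ by \eqref{eq:comm}. If moreover $g\simeq f$, then $g$ is $A$-slow.

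\emph{Step 1. The Gram matrix.} By (iii), $P[ru]\simeq\e v$ and $Q[rv]\simeq\e u$. For $G=Q[v\otimes v]$ we find
\begin{align*}
\e G&\simeq Q\big[v\otimes P[ru]\big]\simeq QP[r\,v\otimes u]=PQ[r\,v\otimes u]\\
&\simeq P\big[Q[rv]\otimes u\big]\simeq\e P[u\otimes u].
\end{align*}
Thus the symmetric matrix function $G$ is both $A$-slow and $B$-slow. Since $h\simeq r+u\cdot v$, we also get
\begin{equation}\label{eq:eig}
P[hu]\simeq(\e+G)v,\qquad Q[hv]\simeq(\e+G)u.
\end{equation}
The vector function $g=Q[v\psi]$ is $A$-slow. It is also $B$-slow, because
$$g\simeq QP[hv\phi]=PQ[hv\phi]\simeq P[\phi\,(\e+G)u].$$

\emph{Step 2. The action of $T$ on the span of $u$ and $v$.} For a pair $w=(w_1,w_2)$ of $\mathbb C^{d_k}$-valued functions put
$$Vw=(v\cdot w_1,\,u\cdot w_2),\qquad\mathbf Gw=\big((\e+G)w_2,\,(\e+G)w_1\big).$$
Suppose that $w$ is both $A$-slow and $B$-slow. Then \eqref{eq:eig} gives $TVw\simeq V\mathbf Gw$. Let $w(y)=e^{iy\mathbf G}w$, $y\in\RR$. The map $G\mapsto e^{iy\mathbf G}$ takes unitary values and is $|y|$-Lipschitz. So $w(y)/(1+|y|)$ is $A$-slow and $B$-slow, uniformly in $y$.

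As $T$ maps $L^2$ contractively into $\mathcal H$, the norm of $e^{iyT}$ on $L^2$ is at most $1+|y|$. Duhamel's formula now gives
$$\|e^{iyT}Vw-Vw(y)\|_2\lesssim(1+|y|)^3\e^{-C}\delta'.$$
The same bound follows for $[e^{iyT}Vw]$. By Fourier inversion, for $\Psi$ supported in $[-4,4]$,
\begin{equation}\label{eq:span}
[\Psi(T)Vw]\lesssim\e^{-C}\delta'\,\|\Psi\|_{C^5}.
\end{equation}

\emph{Step 3. The iterates of $T_r$.} Let $\Xi_i=T_r^i(\psi,0)$. By Lemma \ref{lem:star}, $\|\Xi_i\|_*\lesssim\sigma^{-2}(\sigma/2)^i\delta$. Let $w^i=(0,g)$ for even $i$ and $w^i=(g,0)$ for odd $i$. We claim that
\begin{equation}\label{eq:iter}
\|(T-T_r)\Xi_i-\e^iVw^i\|_2\lesssim\e^{-C}(\sigma/2)^i\delta'.
\end{equation}
Set
$$R(\xi,\eta)=(P[u\eta],Q[v\xi]),\qquad\mathbf J(w_1,w_2)=(Pw_2,Qw_1),\qquad\mathbf P=P\oplus Q,$$
and consider the operators $D_1=T-T_r-VR$ and $D_2=(RT_r-\e\mathbf JR)\mathbf P$. Both have norm $O(\e^{-C})$ on $L^2$. Both also have norm $O(\e^{-C}\delta)$ from $L^\infty$ to $L^2$. For $D_1$ this follows from (iii) and \eqref{eq:comm}. For $D_2$ take $\xi=Pa$ with $|a|\le1$. Then \eqref{eq:comm}, (iii), and \eqref{eq:mult} give in turn, with errors $O(\e^{-C}\delta)$,
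$$P\big[u\,Q[r\xi]\big]\simeq QP[\xi\,ru]\simeq\e\,QP[\xi\,(1+tA)v]\simeq\e\,PQ[v\xi].$$
The second component is symmetric. Therefore $\|D_j\Theta\|_2\lesssim\e^{-C}\|\Theta\|_*$ for $j=1,2$.

We have $\Xi_i=\mathbf P\Theta_i$, where $\|\Theta_0\|_*\le2\delta$ and $\|\Theta_i\|_*\le2\e^{-1}\|\Xi_{i-1}\|_*$ for $i\ge1$. Moreover $R\Xi_0=w^0$ and $\mathbf Jw^i\simeq w^{i+1}$. So the numbers $e_i=\|R\Xi_i-\e^iw^i\|_2$ satisfy
$$e_0=0,\qquad e_{i+1}\le\e e_i+C\e^{-C}(\sigma/2)^i\delta'.$$
Since $\e\le\sigma/4$, we get $e_i\lesssim\e^{-C}(\sigma/2)^i\delta'$. Together with the bound for $D_1\Xi_i$ this proves \eqref{eq:iter}.

\emph{Step 4. Conclusion.} Let $\Phi_i(x)=x^{-i}\Phi(x)$. The norm of $\Phi_i(T)$ on $L^2$ is at most $\sigma^{-i-1}\|\Phi\|_\infty$, and $\|\Phi_i\|_{C^5}\lesssim(1+i)^5\sigma^{-i-5}\|\Phi\|_{C^5}$. As $\|\Xi_i\|_2\le\e^i\|\Xi_0\|_{\mathcal H}$, we may telescope:
$$\Phi(T)\Xi_0=\sum_{i\ge0}\big(\Phi_i(T)\Xi_i-\Phi_{i+1}(T)\Xi_{i+1}\big)=\sum_{i\ge0}\Phi_{i+1}(T)(T-T_r)\Xi_i.$$
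By \eqref{eq:iter} and \eqref{eq:span}, the seminorm $[\cdot]$ of the $i$-th term is at most $C\e^{-C}(1+i)^52^{-i}\delta'\|\Phi\|_{C^5}$. Summing in $i$ finishes the proof.
\end{proof}

\section{Bilinear paraproducts}\label{sec:bil}

Let $L$ be an elementary generator and $S_k=e^{-t_{k+1}L}$. A sequence $Y=(Y_k)_{k\in\ZZ}$ of real functions is \emph{$L$-tame with constant $b$} if $|Y_k|\le1$ and
$$\sup_k\|Y_k\|_2^2+\sum_kt_k\E_L(Y_k)+\sum_k\|Y_k-S_kY_{k+1}\|_1\le b.$$
For example, if $|g|\le1$, then $e^{-t_kL}g$ is tame with constant $C\|g\|_2^2$. Since $0\le1-S_k\le t_{k+1}L$, a tame sequence satisfies
\begin{equation}\label{eq:tame}
\sum_k|\langle Y_{k+1}-Y_k,\phi_k\rangle|\le b\sup_k\|\phi_k\|_\infty+\Big(b\sum_kt_k\E_L(\phi_k)\Big)^{1/2}.
\end{equation}

Throughout this section $Z$ is tame with constant $a$ for a generator whose form is $K$-comparable with $\E_A$. Similarly, $Y$ is tame with constant $b$ for a generator whose form is $K$-comparable with $\E_B$. Further, $h$ is a symbol such that, for some $\alpha,\beta\in(0,1]$ and all $k$,
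$$P_k|h_k|\le\alpha,\qquad Q_k|h_k|\le\beta,\qquad\Var h\le c.$$
Implicit constants may depend on $K$ and on a parameter $0<\ka<1$.

\begin{pro}\label{pro:tri}
We have
$$\sum_k\Big|\int h_k\,(Z_{k+1}-Z_k)\,Y_k\Big|\lesssim\alpha a+(\alpha\beta)^{-\ka}\sqrt{\alpha a\,(\beta b+c)}.$$
\end{pro}

The main point is the following square function estimate, which does not involve $Z$.

\begin{lem}\label{lem:sq}
We have $\sum_k\big[P_k[h_kY_k]\big]_{A,k}^2\lesssim(\alpha\beta)^{-\ka}\alpha\,(\beta b+c)$.
\end{lem}

\begin{proof}
Put $\gamma=\alpha\beta$. By \eqref{eq:schur} the norm of $T_k$ on $\mathcal H_k$ is at most $\sqrt\gamma$. Also $\|Y_k-Q_kY_k\|_{B,k}^2\le t_k\E_B(Y_k)$. So, at the cost of $O(\gamma b)$, it suffices to estimate $\psi_k^0=P_k[h_kQ_kY_k]$.

For $0<\zeta\le1/(2\gamma)$ consider the strictly concave functional
$$\mathcal J_k(\psi,\phi)=2\langle Y_k,\phi\rangle+2\zeta\int h_k\psi\phi-\|\phi\|_{B,k}^2-\zeta\|\psi\|_{A,k}^2.$$
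Its maximum $j_k$ lies in $[0,2b]$. The maximizer $(\psi_k^\zeta,\phi_k^\zeta)$ solves
$$\psi=P_k[h_k\phi],\qquad\phi=Q_kY_k+\zeta Q_k[h_k\psi].$$
A Neumann series gives $|\phi_k^\zeta|\le2$ and $|\psi_k^\zeta|\le2\alpha$. Testing $\mathcal J_{k+1}$ on this pair we obtain
$$j_{k+1}-j_k\ge2\langle Y_{k+1}-Y_k,\phi_k^\zeta\rangle-8\zeta\alpha\|h_{k+1}-h_k\|_1+\frac{t_k}2\big(\E_B(\phi_k^\zeta)+\zeta\E_A(\psi_k^\zeta)\big).$$
Sum over a finite range of $k$, apply \eqref{eq:tame}, and absorb. The result is
\begin{equation}\label{eq:real}
\sum_k\big([\phi_k^\zeta]_{B,k}^2+\zeta[\psi_k^\zeta]_{A,k}^2\big)\lesssim b+\zeta\alpha c.
\end{equation}

We have to pass from $\zeta>0$ to $\zeta=0$. Note that $(\psi_k^\zeta,0)=(1-\zeta T_k^2)^{-1}(\psi_k^0,0)$. For an integer $N\ge2$ the identity
$$\sum_{l=0}^N(-1)^l\binom Nl\frac1{1-ly}=\frac{N!\,(-y)^N}{\prod_{l=1}^N(1-ly)}$$
therefore gives
\begin{equation}\label{eq:extra}
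\sum_{l=0}^N(-1)^l\binom Nl(\psi_k^{l\zeta},0)=\Phi(T_k)(\psi_k^\zeta,0),\qquad\Phi(x)=\frac{N!\,(-\zeta x^2)^N}{\prod_{l=2}^N(1-l\zeta x^2)}.
\end{equation}
Take $\zeta=\gamma^{\ka-1}/(64N)$. By \eqref{eq:real} the terms with $l\ge1$ obey the bound claimed in the lemma.

On $[-\sqrt\gamma,\sqrt\gamma]$ decompose $\Phi=\sum_\sigma\Phi_\sigma$ over $\sigma=2^{-i}\sqrt\gamma$, $i\ge1$. Here $\Phi_\sigma$ is supported in $\{\sigma\le|x|\le4\sigma\}$ and $\|\Phi_\sigma\|_{C^5}\le C_N\sigma^{-5}(\zeta\sigma^2)^N$. Proposition \ref{pro:key} and \eqref{eq:real} give, for large $N$,
$$\Big(\sum_k[\Phi(T_k)(\psi_k^\zeta,0)]_k^2\Big)^{1/2}\lesssim C_N\sum_\sigma\sigma^{-C}(\zeta\sigma^2)^N\Big(\frac{b+c}\gamma\Big)^{1/2}\lesssim C_N\gamma^{\ka N-C}\sqrt{b+c}.$$
The exponent $C$ does not depend on $N$. Choose $N$ with $\ka N-C\ge1$. Since $\gamma^2(b+c)\le\alpha(\beta b+c)$, the lemma follows from \eqref{eq:extra}.
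\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:tri}]
Let $\xi_k=h_kY_k$ and $\Delta_j^2=\sum_k[P_{k+j}\xi_k]_{A,k+j}^2$. By the resolvent identity, $P_{k+j}|h_k|\le\min(1,2^j\alpha)$. Applying Lemma \ref{lem:sq} with $2^{-j}A$ in place of $A$ we get
$$\sum_{j\ge0}2^{-j/2}\Delta_j\lesssim(\alpha\beta)^{-\ka/2}\log(2/\alpha)\sqrt{\alpha(\beta b+c)}.$$
Now write $\xi_k=P_k^2\xi_k+\sum_{j\ge0}(P_{k+j+1}^2-P_{k+j}^2)\xi_k$. We have $|P_k^2\xi_k|\le\alpha$ and $t_k\E_A(P_k^2\xi_k)\le[P_k\xi_k]_{A,k}^2$. By \eqref{eq:tame} the first term contributes $O(\alpha a+\sqrt a\,\Delta_0)$.

For the other terms we use $0\le(1+x/2)^{-2}-(1+x)^{-2}\le4x(1+x)^{-3}$. By the spectral theorem,
$$|\langle Z_{k+1}-Z_k,(P_{k+j+1}^2-P_{k+j}^2)\xi_k\rangle|\le4\big(t_{k+j}\E_A(Z_{k+1}-Z_k)\big)^{1/2}[P_{k+j}\xi_k]_{A,k+j}.$$
The sum over $k$ is $O(2^{-j/2}\sqrt a\,\Delta_j)$, and the proposition follows.
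\end{proof}

\section{Multilinear paraproducts}\label{sec:mul}

In this section we prove Theorem \ref{thm:para}. We need two ways of producing tame sequences.

\begin{lem}\label{lem:tame}
Let $L$ be an elementary generator.
\begin{enumerate}
\item[(i)] Let $Y$ be $L$-tame with constant $b$ and let $0<\tau\le1$. Let $\omega\colon\RR\to[-1,1]$ vanish at $0$ and have two bounded derivatives. Then $\omega(Y_k/\tau)$ is $L$-tame with constant $C_\omega\tau^{-2}b$.
\item[(ii)] Let $0\le g\in L^1\cap L^\infty$ and $Z(t)=\min(e^{-tL}g,1)$. Then each of
$$\sup_t\|Z(t)\|_2^2,\qquad\int_0^\infty\E_L(Z(t))\,dt,\qquad\sum_k\|Z(t_k)-S_kZ(t_{k+1})\|_1$$
is at most $\|g\|_1$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) only the third term in the definition needs comment. Let $y=Y_{k+1}/\tau$. Jensen's inequality for the convex functions $\frac12\|\omega''\|_\infty x^2\pm\omega(x)$ gives
$$|S_k\omega(y)-\omega(S_ky)|\le\tfrac12\|\omega''\|_\infty\big(S_ky^2-(S_ky)^2\big).$$
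The integral of the last bracket is at most $\|y\|_2^2-\|S_ky\|_2^2\le2t_{k+1}\E_L(y)$. It remains to note that $|\omega(Y_k/\tau)-\omega(S_ky)|\lesssim\tau^{-1}|Y_k-S_kY_{k+1}|$.

In (ii) the first bound is clear. Let $\Psi(x)=\int_0^x\min(y,1)\,dy$. By \eqref{eq:BD},
$$-\frac d{dt}\int\Psi(e^{-tL}g)=\E_L(e^{-tL}g,Z(t))\ge\E_L(Z(t)),$$
which gives the second bound. For the third put $U_k=(e^{-t_kL}g-1)_+$. Then $Z(t_k)-S_kZ(t_{k+1})=S_kU_{k+1}-U_k\ge0$, and the integral of this function is at most $\|U_{k+1}\|_1-\|U_k\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:para}]
\emph{Step 1. Reductions.} Sums of a function $(e^{-t'L_1}-e^{-t''L_1})g$ and an element of the kernel of $L_1$ are dense in $L^{p_1}$. For such $f_1$ we have $\int_0^\infty\|L_1e^{-tL_1}f_1\|_{p_1}dt<\infty$. So the convergence statement follows from the maximal inequality.

For the maximal inequality we may restrict $I$ to a finite family and linearize the supremum. The range \eqref{eq:exp} is open. By the multilinear Marcinkiewicz theorem \cite{GLLZ} it is therefore enough to prove, throughout this range, the restricted weak type estimate
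\begin{equation}\label{eq:rw}
\|\Pi^*(\one_{F_1},\ldots,\one_{F_n})\|_{p,\infty}\lesssim\prod_j\nu(F_j)^{1/p_j}.
\end{equation}

We may assume that all the generators are elementary. Indeed, replace each generator $L$ by $L(1+\eta L)^{-1}=\eta^{-1}(1-(1+\eta L)^{-1})$. This preserves \eqref{eq:CF} with the same $K$, by the operator monotonicity of $x/(1+\eta x)$. As $\eta\to0$, each $\Pi_I(\one_{F_1},\ldots,\one_{F_n})$ converges in $L^1$.

Let $H$ be a set of finite positive measure. Multiplying $\nu$ by a constant, we assume that $\nu(H)=1$. To prove \eqref{eq:rw} it suffices to find $H'\subset H$ with $\nu(H')\ge1/2$ and
\begin{equation}\label{eq:goal}
\int_{H'}\Pi^*(\one_{F_1},\ldots,\one_{F_n})\lesssim\prod_j\nu(F_j)^{1/p_j}.
\end{equation}

\emph{Step 2. Discretization.} Call $j$ \emph{small} if $\nu(F_j)\le1$, and \emph{large} otherwise. Let $D=\max(2,\nu(F_1),\ldots,\nu(F_n))$, and fix $\ka>0$ with $(n+5)\ka\le\min_j1/p_j$. Put $\ell_j=C_0\nu(F_j)^{1/p_j}$ for small $j$, and $\ell_j=C_0D^\ka$ for large $j$. Write $U^j(t)=e^{-tL_j}\one_{F_j}$. If $C_0$ is large, then Proposition \ref{pro:lin}, with $q=p_j$ or $q=1/\ka$, gives a set $H'\subset H$ of measure at least $1/2$ on which
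$$\|U^j(t)\|_{V^{5/2}}+\Big(\int_0^\infty|t\partial_tU^j(t)|^2\,\frac{dt}t\Big)^{1/2}\le\ell_j,\qquad j=1,\ldots,n.$$

Let $Z_k^j=\min(U^j(t_k)/\ell_j,1)$ for small $j$, and $Z_k^j=U^j(t_k)$ for large $j$. On $H'$ every $Z^j$ has $V^{5/2}$ norm $O(D^\ka)$. Multiplying all the generators by a number in $[1,2]$ changes neither $\Pi^*$ nor $H'$. By averaging over this number and using Lemma \ref{lem:tame}(ii), we may assume that $Z^j$ is $L_j$-tame with constant $O(1)$ for every small $j$.

Split $\Pi_I$ over the intervals $[t_{k+1},t_k]$ and freeze the factors with $j\ge2$ at $t_k$. By Schwarz's inequality the error on $H'$, including the two incomplete intervals, is $O(\prod_j\ell_j)$. Hence \eqref{eq:goal} will follow once we show that
\begin{equation}\label{eq:disc}
\Big|\sum_k\int\varsigma_k\,(Z_{k+1}^1-Z_k^1)\prod_{j\ge2}Z_k^j\Big|\lesssim D^{5\ka}.
\end{equation}
Here $\varsigma$ is any symbol supported in $H'$ such that, for each $x$, the sequence $\varsigma_k(x)$ is plus or minus the indicator of an interval.

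\emph{Step 3. Two functions.} Let $j\ge2$, and let $\omega,\tau$ be as in Lemma \ref{lem:tame}(i). Let $h$ be a symbol supported in $H$ with $\Var h\le c$, where $c\ge\tau^{-2}$. We claim that
\begin{equation}\label{eq:pair}
\Big|\sum_k\int h_k\,(Z_{k+1}^1-Z_k^1)\,\omega(Z_k^j/\tau)\Big|\lesssim D^{3\ka}\sqrt c.
\end{equation}
We split $h$ according to the density of $H$. A splitting by row and column densities also appears in \cite{THT}.

Let $i\in\{1,j\}$ and $P_k=(1+t_kA_i)^{-1}$. For dyadic $\alpha\in(1/(2D),1]$ we construct partitions $H=\bigcup_\alpha H_k^{i,\alpha}$ and sequences $Z^{i,\alpha}$ such that:
\begin{enumerate}
\item[(a)] for each $x$ the set $\{k:x\in H_k^{i,\alpha}\}$ is an interval, and $P_k\one_{H_k^{i,\alpha}}\le\alpha$;
\item[(b)] $Z^{i,\alpha}$ is $L_i$-tame with constant $O(1/\alpha)$;
\item[(c)] $\sum_k\int_{H_k^{i,\alpha}}\big(|Z_k^i-Z_k^{i,\alpha}|+|Z_{k+1}^i-Z_{k+1}^{i,\alpha}|\big)\lesssim\log D$.
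\end{enumerate}
If $i$ is small, take $H_k^{i,1}=H$ and $Z^{i,\alpha}=Z^i$. Suppose that $i$ is large. Put $\vartheta_l=P_l\one_H$ and $M_k=\sup_{l\le k}\vartheta_l$. For the smallest $\alpha$ take $H_k^{i,\alpha}=H\cap\{M_k\le\alpha\}$ and $Z^{i,\alpha}=Z^i$. For the other $\alpha$ take
$$H_k^{i,\alpha}=H\cap\{\alpha/2<M_k\le\alpha\},\qquad Z_k^{i,\alpha}=e^{-t_kL_i}\one_{F_i\cap\Omega},$$
where $\Omega=\{\sup_l\vartheta_l>\alpha/4\}$.

The function $\xi=P_k\one_{H_k^{i,\alpha}}$ is at most $\alpha$ on $H_k^{i,\alpha}$. Testing $(1+t_kA_i)\xi=\one_{H_k^{i,\alpha}}$ against $(\xi-\alpha)_+$ shows that $\xi\le\alpha$ everywhere. This gives (a). The Hopf-Dunford-Schwartz maximal theorem gives $\nu(\Omega)\lesssim1/\alpha$, whence (b).

For (c) we may assume that $\alpha$ is not the smallest one. Take an integer $k_0$ with $\alpha^{-2}\le2^{k_0}\le2\alpha^{-2}$. For each $x$ there are at most $k_0$ values of $k$ with $M_{k-k_0}(x)\le\alpha/2<M_k(x)$, and they contribute $O(k_0)$. For the remaining $k$ we have $\vartheta_l(x)>\alpha/2$ for some $l\le k-k_0$. By \eqref{eq:BD}, applied to $1-e^{-tL_i}\le tL_i$,
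$$\int_{\{\vartheta_l>\alpha/2\}}e^{-tL_i}\one_{X\setminus\Omega}\lesssim\alpha^{-2}\,t\,\E_{A_i}(\vartheta_l).$$
Since $\sum_lt_l\E_{A_i}(\vartheta_l)\lesssim1$, the sum of these terms over $l\le k-k_0$ and $t\in\{t_k,t_{k+1}\}$ is $O(\alpha^{-2}2^{-k_0})$. This proves (c).

Now split $h_k$ into the $O(\log^2D)$ symbols $h_k\one_{H_k^{1,\alpha}\cap H_k^{j,\beta}}$. By (a) each has variation $O(c)$. By (c) we may replace $Z^1$ and $Z^j$ by $Z^{1,\alpha}$ and $Z^{j,\beta}$, with an error $O(\tau^{-1}\log D)$ for each pair $(\alpha,\beta)$. Apply Proposition \ref{pro:tri} with $A=A_1$ and $B=A_j$. By (b) and Lemma \ref{lem:tame}(i) we have $\alpha a\lesssim1$ and $\beta b\lesssim\tau^{-2}$. So each pair contributes $O(D^{2\ka}\sqrt c)$, and \eqref{eq:pair} follows.

\emph{Step 4. The general case.} We work on $H'$, with $k$ in a finite range outside which $\varsigma_k=0$. For $l\ge0$, $\tau=2^{-l}$, and $j\ge2$ define $q_k^{l,j}(x)\in\tau\ZZ\cap[0,1]$ by induction on $k$. Keep the previous value if it lies within $3\tau/4$ of $Z_k^j(x)$. Otherwise, and at the first step, take the nearest point of $\tau\ZZ$. Between two consecutive changes $Z^j$ moves by at least $\tau/4$. Hence, for each $x$, the vector $q^l=(q^{l,j})_{j\ge2}$ has at most $N_l=C(D^\ka/\tau)^{5/2}$ intervals of constancy.

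Let $\pi(z)=z_2\cdots z_n$ and $Z=(Z^2,\ldots,Z^n)$, and put
$$\mathcal T^l=\pi(q^l)+\nabla\pi(q^l)\cdot(Z-q^l),\qquad\mathcal T^{-1}=0.$$
Then $\mathcal T^l\to\pi(Z)$ uniformly. By Taylor's formula,
$$\mathcal T^l-\mathcal T^{l-1}=e^{l,0}+\sum_{j\ge2}e^{l,j}\,\frac{Z^j-q^{l,j}}\tau,$$
where all the coefficients are $O(\tau^2)$ and depend only on $q^l$ and $q^{l-1}$. We insert these differences in \eqref{eq:disc}.

In the term with $e^{l,0}$ the sum over $k$ telescopes on $O(N_l)$ intervals. By H\"older's inequality and the variation bound for $Z^1$, it is at most
$$C\tau^2N_l^{3/5}D^\ka\lesssim\tau^{1/2}D^{5\ka}.$$

For the other terms let $\omega_0\colon\RR\to[-1,1]$ be smooth, odd, and $2$-periodic, with $\omega_0(y)=y$ for $|y|\le3/4$. Let $\omega_1(y)=\omega_0(y-1)$. Both functions vanish at $0$. We have $(Z^j-q^{l,j})/\tau=\omega_\iota(Z^j/\tau)$, where $\iota$ is the parity of $q^{l,j}/\tau$. For each value of $\iota$, the part of $\varsigma\,e^{l,j}$ where the parity equals $\iota$ is $C\tau^2$ times a symbol of variation $O(N_l)$. By \eqref{eq:pair} these terms are at most
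$$C\tau^2N_l^{1/2}D^{3\ka}\lesssim\tau^{3/4}D^{5\ka}.$$
Summing over $l$ proves \eqref{eq:disc}, and with it the theorem.
\end{proof}

\section{Multipliers for particular generators}\label{sec:ex}

We begin with a multilinear Fourier multiplier theorem that requires no smoothness in the frequency variables. A symmetric L\'evy exponent on $\RR^d$ is a function
$$\Psi(\xi)=M\xi\cdot\xi+\int(1-\cos\xi\cdot y)\,d\mu(y),$$
where $M$ is a non-negative matrix and $\mu\ge0$ integrates $\min(1,|y|^2)$. The corresponding Fourier multipliers are commuting Markov generators. Theorem \ref{thm:main} therefore gives the following.

\begin{cor}
Let $\Psi_1,\ldots,\Psi_n$ be symmetric L\'evy exponents on $\RR^d$. Assume \eqref{eq:exp}, and let $\theta_j=\arcsin|1-2/p_j|$ and $s>5n/2$. Then the Fourier multiplier with symbol $m(\Psi_1(\xi_1),\ldots,\Psi_n(\xi_n))$ maps $L^{p_1}\times\cdots\times L^{p_n}$ to $L^p$ with norm at most $C(p_1,\ldots,p_n,s)\|m\|_{MH(\theta,s)}$. In particular, for the symbol
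$$\frac{\Psi_1(\xi_1)}{\Psi_1(\xi_1)+\cdots+\Psi_n(\xi_n)}$$
the norm is bounded independently of $d$ and of the $\Psi_j$.
\end{cor}

Theorem \ref{thm:main} applies in the same way to a left and a right invariant sub-Laplacian on a unimodular Lie group. Another example is the Laplace-Beltrami operator of a complete manifold together with $-\mathcal Z^2$, where $\mathcal Z$ is a Killing field.

Next we consider twisted paraproducts with rough coefficients. Let $V_1,\ldots,V_n$ be non-zero subspaces of $\RR^d$ in arbitrary position. Let $a_j(x)$ be real symmetric matrices on $V_j$, measurable in $x\in\RR^d$, with $K^{-1}\le a_j\le K$. Let $L_j$ be the operator of the form $\int a_j\nabla_{V_j}f\cdot\nabla_{V_j}f\,dx$. In general these operators do not commute.

\begin{cor}
Let $m$ satisfy the Mikhlin-H\"ormander condition on $(0,\infty)^n$ of an order $s>n(d/2+2)$. Then $B_m$, defined by the above operators, is bounded for all exponents \eqref{eq:exp}.
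\end{cor}

\begin{proof}
Condition \eqref{eq:CF} holds with $A_j=-\Delta_{V_j}$. On almost every translate of $V_j$ the operator $L_j$ is uniformly elliptic, so it has Gaussian heat kernel bounds with uniform constants. By \cite{DOS} and Fubini's theorem, \eqref{eq:IP} holds with $\theta_j=0$ and any $\rho>d/2$.
\end{proof}

For a single operator \eqref{eq:CF} is automatic, and positivity can be dropped. The case $n=2$ of the next corollary is \cite[Theorem 2.3]{W} with the same order of smoothness, but without the product formula and without the restriction $p>1$.

\begin{cor}
Let $L$ be non-negative and self-adjoint, and let $e^{-tL}$ be contractive on all $L^q$, $1\le q\le\infty$. Assume that $L$ has a Mikhlin-H\"ormander calculus of order $\rho$, and that $m$ satisfies the Mikhlin-H\"ormander condition of an order $s>n(\rho+2)$. Then $B_m$, with $L_1=\cdots=L_n=L$, is bounded for all exponents \eqref{eq:exp}.
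\end{cor}

\begin{proof}
The results quoted from \cite{CD,LMX} hold for such semigroups, so we only need Theorem \ref{thm:para}. As in Step 1 of its proof, we may assume that $L=c(1-S)$, where $S$ is self-adjoint and contractive on $L^1$ and $L^\infty$. Write its kernel as $\varsigma(x,y)|S|(x,dy)$, with $|\varsigma|=1$ and $\varsigma(y,x)=\overline{\varsigma(x,y)}$. Then
$$\tilde Sg(x,z)=\int g(y,z\varsigma(x,y))\,|S|(x,dy)$$
is symmetric and sub-Markovian on $X\times\{|z|=1\}$, and it maps $zf(x)$ to $zSf(x)$. Now apply Theorem \ref{thm:para} to $c(1-\tilde S)$ and the functions $zf_j(x)$.
\end{proof}

\begin{remark}
Condition \eqref{eq:CF} cannot be omitted from Theorem \ref{thm:para}, for any pair of exponents. Let $\nu$ be the standard Gaussian measure on $\RR^d$, and let $L_1,L_2$ have the forms $\int M_j\nabla f\cdot\nabla f\,d\nu$. Suppose that $M_1$ has orthonormal eigenvectors $e_i$ with eigenvalues $R^{2i}$, and $M_2$ has orthonormal eigenvectors $e_j'$ with eigenvalues $R^{2j-1}$. For $f_1=a\cdot x$ and $f_2=b\cdot x$ the limit of $\Pi_I(f_1,f_2)$ is a quadratic polynomial. As $R\to\infty$ its mean tends to
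$$\sum_{i\ge j}(a\cdot e_i)(e_i\cdot e_j')(e_j'\cdot b).$$
Triangular truncation of $d\times d$ matrices has norm of order $\log d$ \cite{KP}, and by convexity this norm is attained at an orthogonal matrix. All $L^p(\nu)$ quasi-norms are equivalent on quadratic polynomials, uniformly in $d$. So the best constant for such pairs is at least $c\log d$, and a direct sum over $d$ gives a pair for which the paraproduct is unbounded.
\end{remark}

\end{document}
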